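# A super-expander with a fibred coarse embedding into Hilbert space

Claude

*Autonomous unpublished manuscript*

**Abstract.** Coarse embeddability into Hilbert space can be relaxed by allowing a uniformly convex target, or by asking only for compatible local embeddings, as in a fibred coarse embedding. We show that the second property does not imply the first. We construct bounded degree graphs that admit a fibred coarse embedding into Hilbert space and yet are expanders with respect to every Banach space of nontrivial type. In particular, there is a super-expander that satisfies the maximal coarse Baum–Connes conjecture. The main tool is a product of signed graphs indexed by the distant pairs of a Hamming cube. It improves the Hilbert geometry of a graph while keeping the vector-valued norm of its signed adjacency operator small.

## 1 Introduction

Coarse embeddings of graphs into Banach spaces play a role in index theory, geometric group theory and algorithm design. Yu [17] derived the coarse Baum–Connes conjecture for a bounded geometry space from a coarse embedding into Hilbert space, but expanders have no such embedding. This led to two weaker hypotheses. Kasparov and Yu [10] considered coarse embeddings into uniformly convex spaces. Chen, Wang and Yu [5] kept the Hilbert target and introduced *fibred* coarse embeddings, which are compatible families of embeddings of large balls. These exist for all graph sequences with girth tending to infinity and for all box spaces of a-T-menable groups, and hence for many expanders.

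The basic obstruction to the first hypothesis is a Poincaré inequality. Finite connected graphs $H_J$ of bounded degree with $|V(H_J)|\to\infty$ form an *$X$-expander* if, for some $C$, all $J$ and all $F:V(H_J)\to X$,
$$\sum_{v}\|F(v)-\mathrm E F\|^2\le C\sum_{uv\in E(H_J)}\|F(u)-F(v)\|^2. \tag{1}$$
Such a sequence does not coarsely embed into $X$. It is a *super-expander* if it is an $X$-expander for every uniformly convex $X$. Lafforgue built super-expanders from strong property (T) [11], and then treated the larger class of spaces of nontrivial type [12]. Mendel and Naor [13] gave a zigzag construction and asked for super-expanders of large girth. Further examples come from warped cones [16]. In the opposite direction, the recent preprint [18] constructs a superreflexive space whose sphere does not embed uniformly into Hilbert space, using a criterion in which (1) fails for a classical expander.

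This leaves the question of how the two hypotheses are related. Does every bounded geometry space with a fibred coarse embedding into Hilbert space coarsely embed into some uniformly convex space, or can it even be a super-expander? This is the girth question with Hilbert space in place of a tree as the local model. To our knowledge it has been open, and we settle it here. Our contributions are the following.

- We construct a sequence that is an $X$-expander for **every** $X$ of nontrivial type and admits a fibred coarse embedding into Hilbert space (Theorem 3).
- We construct bounded degree graphs that coarsely embed into Hilbert space and have double covers, of diverging injectivity radius, that coarsely embed into no space of nontrivial type (Theorem 1 and Corollary 1). These covers contain no weakly embedded expander. The closest earlier examples are the relative expanders of Arzhantseva and Tessera [2], which are Cayley graphs and exclude uniformly curved targets.
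- We give a general procedure that turns such double covers into expanders with a fibred coarse embedding (Theorem 2).

Section 2 sets up signed graphs, and Section 3 builds the double covers. Section 4 passes to expanders, and Section 5 discusses the scope of the result. The proofs are collected in Appendix A.

## 2 Signed Graphs

Multiple edges are allowed throughout. Finite sets carry the uniform probability, and for $f:S\to X$ we write $\|f\|=(\mathrm E\|f(s)\|^2)^{1/2}$. As in [3], we describe double covers by signs.

**Definition 1.** A *signed graph of exponent $n\ge1$* is a finite connected $2^n$-regular bipartite graph $G$, with sides $U_0,U_1$, edge set $\Omega$ and endpoint maps $\pi_i:\Omega\to U_i$, together with a map $\sigma:\Omega\to\{\pm1\}$. Its double cover $\widetilde G$ has vertices $(u,s)$, $s=\pm1$, and an edge from $(\pi_0\omega,s)$ to $(\pi_1\omega,\sigma(\omega)s)$ for each $\omega$ and $s$. We put $\iota(u,s)=(u,-s)$.

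We track four features of $G$.

- The *norm* $\lambda_X(G)$ is the supremum of $|\mathrm E_\omega\,\sigma(\omega)\langle f(\pi_0\omega),g(\pi_1\omega)\rangle|$ over $f:U_0\to X$ and $g:U_1\to X^*$ with $\|f\|,\|g\|\le1$.
- The *Poincaré constant* $\gamma_X(G)$ is the least $\gamma$ such that $\|f\|\le\gamma\,\mathcal E(f)$ for all $f:U_0\sqcup U_1\to X$, where $\mathcal E(f)^2=\mathrm E_\omega\|f(\pi_0\omega)-\sigma(\omega)f(\pi_1\omega)\|^2$. It is $\infty$ if there is no such $\gamma$.
- The *systole* $\operatorname{sys}(G)$ is the least length of a closed walk whose signs multiply to $-1$. Thus $d(p,\iota p)\ge\operatorname{sys}(G)$ in $\widetilde G$.
- An *$(\eta,L)$-labelling* is a random labelling of the vertices with two properties. Adjacent vertices get different labels with probability at most $\eta$. Vertices that get equal labels with probability greater than $1/2$ are at distance at most $L$.

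**Proposition 1.**

(i) *If $\lambda_X(G)\le1/2$, then $\gamma_X(G)\le4$.*

(ii) *With $C_X=4\gamma_X(G)^2$, every $F:V(\widetilde G)\to X$ satisfies*
$$\sum_p\|F(p)-F(\iota p)\|^2\le C_X\sum_{pq\in E(\widetilde G)}\|F(p)-F(q)\|^2. \tag{2}$$

(iii) *Suppose that for each $j\ge1$ there is $L_j$ such that every graph $G_J$ in a sequence has a $(2^{-j},L_j)$-labelling. Then there are a nondecreasing function $\rho\to\infty$ and maps $\varphi_J$ from $V(G_J)$ to Hilbert space with*
$$\rho(d(u,v))\le\|\varphi_J(u)-\varphi_J(v)\|\le d(u,v). \tag{3}$$

## 3 Construction of the Double Covers

We begin with notation. Write $[m]=\{1,\dots,m\}$, and let $|\xi|$ be the Hamming weight of $\xi\in\mathbb F_2^N$. For $z\in\mathbb C$, let $T_z$ multiply each Walsh function of degree $k$ on $\mathbb F_2^N$ by $e^{-zk}$. A Banach space has *nontrivial type* if, for some $p\in(1,2]$ and $T<\infty$, sums with independent random signs satisfy $(\mathrm E\|\sum\pm x_i\|^2)^{1/2}\le T(\sum\|x_i\|^p)^{1/p}$. All uniformly convex spaces have this property. It passes to complexifications, so we may work with complex spaces.

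Let $\mathcal X_j$ be the class of complex Banach spaces $X$ satisfying the following conditions.

**(A1)** The norm of $T_z$ on $L_2(\mathbb F_2^N;X)$ is at most $j$, for all $N$ and all $z\ne0$ with $|\arg z|<1/j$.

**(A2)** Let $Y$ be $X$ or $X^*$, let $S$ be a finite set, and let $K=2^j$. Any i.i.d. finitely valued mean zero random vectors $W_1,\dots,W_K$ in $L_2(S;Y)$ satisfy $\mathrm E\|K^{-1}\sum_cW_c\|^2\le\frac14\mathrm E\|W_1\|^2$.

Each space of nontrivial type lies in $\mathcal X_j$ for all large $j$ (Lemma 4). For (A1) this is Pisier's holomorphic semigroup theorem [14], which is also used for the base graphs in [13].

The construction has three steps.

(1) A product operation doubles the systole and creates a new labelling, while keeping the norm small.

(2) A second operation lowers the degree, at a small cost in the norm.

(3) We alternate these operations, starting from a graph of norm zero.

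The main difficulty lies in step (1). The distance parameter of the new labelling must not depend on the input graph, since the inputs become arbitrarily large.

### 3.1 The cube product

For $0<\delta<1/4$, a *$\delta$-frame* is a list $\xi_1,\dots,\xi_{2^b}$ of vectors in $\mathbb F_2^N$ of weight at most $\delta N$ that contains $0$ and every unit vector. Repetitions are allowed. The set of *far pairs* is
$$\mathcal T=\{\tau=(\tau_0,\tau_1)\in\mathbb F_2^N\times\mathbb F_2^N:\ |\tau_0+\tau_1|\ge N/4\}.$$

**Definition 2.** Let $G$ be a signed graph. For $\boldsymbol\omega=(\omega_\tau)\in\Omega^{\mathcal T}$, $i\in\{0,1\}$ and $y\in\mathbb F_2^N$, put
$$v_{i,y}(\boldsymbol\omega)=\Big(i,\ y,\ (\pi_i\omega_\tau)_{\tau:\tau_i=y},\ (\omega_\tau)_{\tau:\tau_i\ne y}\Big),\qquad \alpha_y(\boldsymbol\omega)=\prod_{\tau:\tau_0=y}\sigma(\omega_\tau).$$
The *cube product* $G^\square$ has these tuples as vertices. We say that $v_{i,y}(\boldsymbol\omega)$ lies on side $i$ and has *position* $(i,y)$. Each triple $(y,h,\boldsymbol\omega)$ with $h\in[2^b]$ is an edge of sign $\alpha_y(\boldsymbol\omega)$ from $v_{0,y}(\boldsymbol\omega)$ to $v_{1,y+\xi_h}(\boldsymbol\omega)$.

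For a given $\tau$, vertices at positions $(0,\tau_0)$ and $(1,\tau_1)$ record one endpoint of $\omega_\tau$. All other vertices record $\omega_\tau$ itself. If $G$ has exponent $n$, then $G^\square$ is $2^{b+tn}$-regular, where $t=\#\{\xi:|\xi|\ge N/4\}$.

**Lemma 1.** *The graph $G^\square$ is connected. With $\ell(L)=(N+1)(1+|\mathcal T|(L+1))$, the following hold.*

(i) *$G^\square$ has a $(3\delta,\ell(0))$-labelling.*

(ii) *If $G$ has an $(\eta,L)$-labelling, then $G^\square$ has a $(|\mathcal T|\eta,\ell(L))$-labelling.*

(iii) *$\operatorname{sys}(G^\square)\ge2\operatorname{sys}(G)$.*

(iv) *For every $X$, we have $\gamma_X(G^\square)\le\Theta(\gamma_X(G)+1)$, where $\Theta=(N+1)2^{(N+b)/2}$.*

Part (i) needs no assumption on $G$. The next lemma shows that the product can nevertheless retain a small norm.

**Lemma 2.** *Given $j\ge1$, $\delta\in(0,1/4)$ and $\varepsilon\in(0,1)$, there are a $\delta$-frame and $\varepsilon'\in(0,1/2]$ such that, for every $X\in\mathcal X_j$ and every signed graph $G$,*
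$$\lambda_X(G)\le\varepsilon'\quad\Longrightarrow\quad\lambda_X(G^\square)\le\varepsilon.$$

The copies of $G$ control correlations across far pairs, and analytic continuation transfers this control to the edges.

### 3.2 Degree reduction

The second operation is a variant of the zigzag product [15, 13]. Call $n\ge1$ *$j$-admissible* if $(1+2^jk)(2jk+1)\le n$, where $k=\lfloor n^{1/4}\rfloor$. For fixed $j$, all large $n$ are admissible.

**Lemma 3.** *Let $G$ have $j$-admissible exponent $n$. There is a signed graph $G'$ of exponent $n-1$ such that:*

(i) *$\lambda_X(G')\le\lambda_X(G)+2^{2-\lfloor n^{1/4}\rfloor}$ for all $X\in\mathcal X_j$;*

(ii) *if $G$ has an $(\eta,L)$-labelling, then $G'$ has an $(\eta,3L+2)$-labelling;*

(iii) *$\operatorname{sys}(G')\ge\operatorname{sys}(G)$;*

(iv) *$\gamma_X(G')\le7\gamma_X(G)+3$ for every $X$.*

### 3.3 The iteration

A given space $X$ may lie outside the first few classes $\mathcal X_j$. Part (iv) of Lemmas 1 and 3 handles those levels, in the manner of the diagonal argument in [13].

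**Theorem 1.** *There are signed graphs $G_J$, $J\ge1$, all of the same degree, such that:*

(i) *there are maps $\varphi_J$ satisfying (3) with a common $\rho\to\infty$;*

(ii) *$\operatorname{sys}(G_J)\ge2^{J+1}$;*

(iii) *$\sup_J\gamma_X(G_J)<\infty$ for every Banach space $X$ of nontrivial type.*

A *weak embedding* of an expander is a sequence of uniformly Lipschitz maps whose largest fibres contain a vanishing proportion of the vertices.

**Corollary 1.** *The sequence $(\widetilde G_J)$ coarsely embeds into no Banach space of nontrivial type, and no expander weakly embeds into it.*

## 4 From double covers to expanders

We recall [5, Definition 2.1] for a coarse disjoint union of finite graphs $\Lambda_J$. A *fibred coarse embedding* into a Hilbert space $\mathcal H$ consists of Hilbert spaces $\mathcal H_x$, points $s(x)\in\mathcal H_x$, and nondecreasing functions $\rho_1,\rho_2\to\infty$. For each $r$ and all large $J$, every $A\subset V(\Lambda_J)$ of diameter less than $r$ must carry surjective affine isometries $t_A(x):\mathcal H_x\to\mathcal H$, $x\in A$, such that:

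(a) $\rho_1(d(x,y))\le\|t_A(x)s(x)-t_A(y)s(y)\|\le\rho_2(d(x,y))$ for $x,y\in A$;

(b) $t_A(x)t_{A'}(x)^{-1}$ does not depend on $x\in A\cap A'$.

Inequality (2) says that the distant points $p$ and $\iota p$ behave on average as if they were adjacent. We can therefore use these pairs in place of the edges of an expander. Let $B_J$ be finite connected graphs of bounded degree, with double covers $\widetilde B_J$ and deck involutions $\iota$. Consider the following conditions.

**(B1)** The graphs $B_J$ have maps $\varphi_J$ satisfying (3) with a common $\rho\to\infty$.

**(B2)** $\min_p d(p,\iota p)\to\infty$ as $J\to\infty$.

**(B3)** For each $X$ of nontrivial type, the covers $\widetilde B_J$ satisfy (2) with $C_X$ independent of $J$.

**Theorem 2.** *From any sequence satisfying (B1)–(B3), one obtains bounded degree graphs $\Lambda_J$, each a union of cliques and copies of $\widetilde B_J$, with two properties. They form an $X$-expander for every $X$ of nontrivial type, and they admit a fibred coarse embedding into Hilbert space.*

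The graphs of Theorem 1 satisfy (B1)–(B3) by Proposition 1(ii). This gives the main result.

**Theorem 3.** *There is a sequence of finite connected graphs of bounded degree that is an $X$-expander for every Banach space $X$ of nontrivial type and admits a fibred coarse embedding into Hilbert space. In particular, it is a super-expander and coarsely embeds into no uniformly convex space.*

A bounded geometry space with a fibred coarse embedding into Hilbert space satisfies the maximal coarse Baum–Connes conjecture [5, Theorem 1.1]. Its boundary groupoid is a-T-menable [8, Theorem 1]. Hence we also obtain the following.

**Corollary 2.** *There is a super-expander that satisfies the maximal coarse Baum–Connes conjecture and has an a-T-menable boundary groupoid.*

## 5 Summary and Discussion

We have shown that compatible Hilbert embeddings on arbitrarily large balls do not prevent expansion with respect to all spaces of nontrivial type. The obstruction already appears in double covers of Hilbert embeddable graphs. This contrasts with [1], where passing to homology covers produces Hilbert embeddability.

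Our graphs have short cycles, so we make no claim about girth. The control function $\rho$ comes from an iterated choice of parameters and has not been optimized. The construction does not produce Cayley graphs, and it would be interesting to know whether a box space of an a-T-menable group can be a super-expander.

## Appendix A. Technical proofs

### A.1 Some technical lemmas

**Lemma 4.** *A complex Banach space $X$ of nontrivial type belongs to $\mathcal X_j$ for all large $j$.*

*Proof.* Pisier's theorem [14] provides $\phi>0$ and $M<\infty$ such that $\|T_z\|\le M$ on $L_2(\mathbb F_2^N;X)$ for all $N$ whenever $|\arg z|<\phi$. This gives (A1) for large $j$.

The dual $X^*$ also has nontrivial type [6, Chapter 13]. If $Y$ has type $p\le2$ with constant $T$, so does $L_2(S;Y)$, by Minkowski's inequality. Symmetrization then yields
$$\Big(\mathrm E\big\|K^{-1}\textstyle\sum_cW_c\big\|^2\Big)^{1/2}\le2TK^{1/p-1}(\mathrm E\|W_1\|^2)^{1/2}.$$
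This gives (A2) for large $j$. ∎

Let $Z=\mathbb F_2^r$, $K=2^j$ and $k\ge1$. For $\theta=(x_0,(x_{l,c})_{l\in[k],c\in[K]})\in Z^{1+kK}$ and $a\in[K]^k$, put
$$S(\theta,a)=x_0+\sum_{l=1}^kx_{l,a_l}.$$

**Lemma 5.** *Let $\theta$ be uniform. If $a\ne a'$, then $(S(\theta,a),S(\theta,a'))$ is uniform on $Z^2$. If $X\in\mathcal X_j$ and $F$ is a mean zero function from $Z$ to $X$ or $X^*$, then*
$$\mathrm E_\theta\|\mathrm E_aF(S(\theta,a))\|^2\le4^{-k}\|F\|^2.$$

*Proof.* The difference $S(\theta,a)-S(\theta,a')$ is uniform and does not involve $x_0$. Given all the $x_{l,c}$, the point $S(\theta,a)$ is uniform. This proves the first claim.

Put $A_lF(x)=K^{-1}\sum_cF(x+x_{l,c})$. For fixed mean zero $F$, the translates $F(\cdot+x_{l,c})$ are i.i.d. mean zero vectors of norm $\|F\|$. So (A2) gives $\mathrm E\|A_lF\|^2\le\|F\|^2/4$. The operators $A_l$ are independent and preserve mean zero functions. Hence $\mathrm E\|A_k\cdots A_1F\|^2\le4^{-k}\|F\|^2$. Finally, $A_k\cdots A_1F(x_0)=\mathrm E_aF(S(\theta,a))$. ∎

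The last lemma is a switching argument of the kind used in [7].

**Lemma 6.** *Let $W$ be a graph with degrees at most $\Delta$, and let $Q,Q'$ be disjoint vertex sets of equal size. Suppose this size is large enough in terms of $\Delta$ and $\ell$. Then one can add a perfect matching $M$ between $Q$ and $Q'$ so that no cycle of length at most $\ell$ uses an edge of $M$.*

*Proof.* Call a cycle bad if it uses an edge of $M$. Choose $M$ to minimize lexicographically the numbers of bad cycles of lengths $1,\dots,\ell$. Suppose that a shortest bad cycle has length $g\le\ell$ and contains $xx'\in M$, with $x\in Q$. By the degree bound, some $yy'\in M$, with $y\in Q$, has both ends at distance greater than $\ell$ from $\{x,x'\}$. Replace these two edges by $xy'$ and $yx'$.

Take a cycle through a new edge and delete its new edges. What remains is one or two paths in the old graph that avoid the edges $xx'$ and $yy'$. If one of them joins $\{x,x'\}$ to $\{y,y'\}$, the cycle is longer than $\ell$. Otherwise the paths join $x$ to $x'$ and $y$ to $y'$. Each then closes up to an old bad cycle, so the length is at least $2g$.

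Thus no bad cycle of length at most $g$ is created, and one of length $g$ is destroyed. This contradicts minimality. ∎

### A.2 Proof of Proposition 1

(i) Let $f_i=f|_{U_i}$. The operator $Af_0(u)=\mathrm E[\sigma(\omega)f_0(\pi_0\omega)\mid\pi_1\omega=u]$ has norm $\lambda_X(G)$, and $\|Af_0-f_1\|\le\mathcal E(f)$. Hence $\|f_1\|\le\frac12\|f_0\|+\mathcal E(f)$. Also $\|f_0\|\le\|f_1\|+\mathcal E(f)$. So both norms are at most $4\mathcal E(f)$.

(ii) Put $f(u)=F(u,1)-F(u,-1)$. Then $f(\pi_0\omega)-\sigma(\omega)f(\pi_1\omega)$ is the difference of the increments of $F$ along the two lifts of $\omega$. Therefore
$$|\Omega|\,\mathcal E(f)^2\le2\sum_{pq}\|F(p)-F(q)\|^2.$$
The left side of (2) equals $2|V(G)|\,\|f\|^2$, and $|V(G)|\le|\Omega|$. This gives (2).

(iii) Let $\Pi_j$ be the $j$-th labelling of $G_J$. Associate orthonormal vectors $e_\bullet$ with the labels, and fix a vertex $u_0$. In a direct sum of $L_2$ spaces, put
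$$\varphi_J(u)=\bigoplus_j2^{-1/2}\big(e_{\Pi_j(u)}-e_{\Pi_j(u_0)}\big).$$
Then $\|\varphi_J(u)-\varphi_J(v)\|^2=\sum_j\mathrm P(\Pi_j(u)\ne\Pi_j(v))\le d(u,v)$. Each $j$ with $L_j<d(u,v)$ contributes at least $1/2$ to the sum. So we may take $\rho(t)^2=\frac12\#\{j:\max(j,L_j)<t\}$. ∎

### A.3 Proof of Lemma 1

The frame contains $0$ and the unit vectors. So for fixed $\boldsymbol\omega$, any two vertices $v_{i,y}(\boldsymbol\omega)$ are joined by a path of length at most $N+1$. Suppose that $\boldsymbol\omega,\boldsymbol\omega'$ differ only at $\tau$ and that $\pi_i\omega_\tau=\pi_i\omega'_\tau$. Then $v_{i,\tau_i}(\boldsymbol\omega)=v_{i,\tau_i}(\boldsymbol\omega')$.

If two edges of $G$ have endpoints within distance $L$, we can pass from one to the other by at most $L+1$ changes of this kind. Changing one coordinate at a time gives
$$d\big(v_{i,y}(\boldsymbol\omega),v_{i',y'}(\boldsymbol\omega')\big)\le\ell(L) \tag{4}$$
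whenever, for every $\tau$, some endpoint of $\omega_\tau$ is within distance $L$ of some endpoint of $\omega'_\tau$. In particular, $G^\square$ is connected.

(i) We use coordinate sampling, as in [9]. Let $I$ be a list of three independent uniform elements of $[N]$. For a vertex $v_{i,y}(\boldsymbol\omega)$, let $C$ be the set of points of the cube that agree with $y$ on $I$. The label of the vertex consists of $C$ and, for each $\tau$, the entry
$$\begin{cases}\pi_0\omega_\tau&\text{if }\tau_1\notin C,\\ \pi_1\omega_\tau&\text{if }\tau_1\in C,\ \tau_0\notin C,\\ \text{blank}&\text{if }\tau_0,\tau_1\in C.\end{cases}$$
The label depends only on the vertex. Indeed, the second case cannot occur at position $(0,\tau_0)$, the first cannot occur at $(1,\tau_1)$, and all other positions record $\omega_\tau$.

The ends of an edge $(y,h,\boldsymbol\omega)$ have equal labels unless $I$ meets the support of $\xi_h$. This has probability at most $3\delta$.

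Now suppose that $v_{i,y}(\boldsymbol\omega)$ and $v_{i',y'}(\boldsymbol\omega')$ have equal labels with probability greater than $1/2$. Fix $\tau$. The points $\tau_0,\tau_1$ agree on $I$ with probability at most $(3/4)^3<1/2$. So for some $I$ the labels are equal and their $\tau$-entry is not blank. Thus $\omega_\tau$ and $\omega'_\tau$ share an endpoint. This holds for every $\tau$, and (4) applies with $L=0$.

(ii) For $v=v_{i,y}(\boldsymbol\omega)$, put $p_\tau(v)=\pi_1\omega_\tau$ if $(i,y)=(1,\tau_1)$, and $p_\tau(v)=\pi_0\omega_\tau$ otherwise. This depends only on $v$. Given the labelling $\Pi$ of $G$, label $v$ by $(\Pi(p_\tau v))_\tau$.

Each $p_\tau$ sends adjacent vertices to equal or adjacent vertices. So the ends of an edge have different labels with probability at most $|\mathcal T|\eta$. If the labels of $v,v'$ agree with probability greater than $1/2$, then $d(p_\tau v,p_\tau v')\le L$ for all $\tau$. Now apply (4).

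(iii) The sign of $(y,h,\boldsymbol\omega)$ is $\prod_\tau\sigma_\tau$, where $\sigma_\tau=\sigma(\omega_\tau)$ if $y=\tau_0$, and $\sigma_\tau=1$ otherwise. Given a negative closed walk, choose $\tau$ whose factors $\sigma_\tau$ multiply to $-1$ along it. The walk must visit position $(0,\tau_0)$.

Cut the walk into segments at its visits to positions $(0,\tau_0)$ and $(1,\tau_1)$. Along a segment, $\omega_\tau$ is a fixed edge $e$ of $G$, because the inner vertices record it. There are two cases.

- If the ends have the same position, they record the same endpoint of $e$. The segment contributes $1$ or $\sigma(e)^2=1$.
- If the ends have different positions, they record the two endpoints of $e$, and the segment contributes $\sigma(e)$. Its length is at least $2$, since $|\tau_0+\tau_1|>\delta N$.

The segments of the second kind therefore trace a negative closed walk in $G$ of at most half the original length.

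(iv) Given $f$ on $V(G^\square)$, define elements of $L_2(\Omega^{\mathcal T};X)$ by $\Phi_{0,y}=\alpha_y\cdot(f\circ v_{0,y})$ and $\Phi_{1,y}=f\circ v_{1,y}$. Then
$$\|f\|^2=\mathrm E_{i,y}\|\Phi_{i,y}\|^2,\qquad\mathcal E(f)^2=\mathrm E_{y,h}\|\Phi_{0,y}-\Phi_{1,y+\xi_h}\|^2.$$
Each difference on the right has norm at most $2^{(N+b)/2}\mathcal E(f)$. Hence any two of the $\Phi_{i,y}$ are within $\Theta\mathcal E(f)$ of each other.

Fix $\tau$ and freeze the other coordinates of $\boldsymbol\omega$. Then $\Phi_{0,\tau_0}=\sigma(\omega_\tau)f_0(\pi_0\omega_\tau)$ and $\Phi_{1,\tau_1}=f_1(\pi_1\omega_\tau)$ for some $f_i:U_i\to X$. Apply the definition of $\gamma_X(G)$ and average over the frozen coordinates to get
$$\tfrac12\big(\|\Phi_{0,\tau_0}\|^2+\|\Phi_{1,\tau_1}\|^2\big)\le\gamma_X(G)^2\Theta^2\mathcal E(f)^2.$$
So one of the $\Phi_{i,y}$ has norm at most $\gamma_X(G)\Theta\mathcal E(f)$. All of them then have norm at most $(\gamma_X(G)+1)\Theta\mathcal E(f)$. ∎

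### A.4 Proof of Lemma 2

There is $\varepsilon'\in(0,1/2]$ with the following property. If $w$ is holomorphic on the sector $|\arg z|<1/j$ and $|w|\le j$ there, then
$$\sup_{t\in[1,2]}|w(t)|\le2\varepsilon'\quad\Longrightarrow\quad|w(\delta)|\le\varepsilon/2. \tag{5}$$
Otherwise Montel's theorem would give a holomorphic limit that vanishes on $[1,2]$ but not at $\delta$.

For $t>0$, the operator $T_t$ is convolution with the law $\nu_t$ of $N$ independent bits of mean $(1-e^{-t})/2$. This mean exceeds $0.3$ for $t\ge1$, and it is at most $\delta/2$ for $t=\delta$. By Chebyshev's inequality we can choose $N\ge1/\delta$ such that
$$\nu_t(|\xi|<N/4)\le\varepsilon'\quad(t\ge1),\qquad\nu_\delta(|\xi|>\delta N)\le\varepsilon/8.$$
Condition $\nu_\delta$ on the ball $\{|\xi|\le\delta N\}$ and approximate its weights by positive dyadic rationals. This gives a probability $\nu$ with support exactly that ball and $\sum_\xi|\nu(\xi)-\nu_\delta(\xi)|\le\varepsilon/2$. Such a $\nu$ is the law of a uniform entry of some $\delta$-frame. We use this frame.

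Let $X\in\mathcal X_j$ and $\lambda_X(G)\le\varepsilon'$. Take $f,g$ as in the definition of $\lambda_X(G^\square)$, and put
$$\Phi(y,\boldsymbol\omega)=\alpha_y(\boldsymbol\omega)f(v_{0,y}(\boldsymbol\omega)),\qquad\Psi(y,\boldsymbol\omega)=g(v_{1,y}(\boldsymbol\omega)),$$
$$c(\xi)=\mathrm E_{y,\boldsymbol\omega}\langle\Phi(y,\boldsymbol\omega),\Psi(y+\xi,\boldsymbol\omega)\rangle.$$
Since $\|\Phi\|,\|\Psi\|\le1$, we have $|c(\xi)|\le1$. The quantity to be bounded is $|\sum_\xi\nu(\xi)c(\xi)|$.

Suppose that $|\xi|\ge N/4$. For fixed $y$, let $\tau=(y,y+\xi)$ and freeze all coordinates except $\omega_\tau$. Then $\Phi(y,\boldsymbol\omega)$ is $\sigma(\omega_\tau)$ times a function of $\pi_0\omega_\tau$, and $\Psi(y+\xi,\boldsymbol\omega)$ is a function of $\pi_1\omega_\tau$. Apply the definition of $\lambda_X(G)$, and then the Cauchy–Schwarz inequality in $y$ and the frozen coordinates. This gives $|c(\xi)|\le\varepsilon'$.

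Now let $w(z)=\mathrm E_{y,\boldsymbol\omega}\langle T_z\Phi,\Psi\rangle$, where $T_z$ acts in $y$. This function is entire, and it is bounded by $j$ on the sector by (A1). For $t>0$ we have $w(t)=\sum_\xi\nu_t(\xi)c(\xi)$, so $|w(t)|\le2\varepsilon'$ on $[1,2]$. By (5),
$$\Big|\sum_\xi\nu(\xi)c(\xi)\Big|\le|w(\delta)|+\varepsilon/2\le\varepsilon.\qquad∎$$

### A.5 Proof of Lemma 3

Let $K=2^j$, $k=\lfloor n^{1/4}\rfloor$, $r=2jk+1$ and $Z=\mathbb F_2^r$. By admissibility, $|Z|^{1+kK}$ divides $2^n$. So for $i=0,1$ there is a map $\theta_i:\Omega\to Z^{1+kK}$ that is uniformly distributed on each fibre of $\pi_i$.

Give $G'$ the sides $U_i\times Z$ and the edge set $\Omega\times[K]^k\times[K]^k$, with
$$\pi_i'(\omega,a_0,a_1)=\big(\pi_i\omega,\ S(\theta_i(\omega),a_i)\big),\qquad\sigma'(\omega,a_0,a_1)=\sigma(\omega).$$
Each vertex has degree $2^{n-r}K^{2k}=2^{n-1}$.

The projection $G'\to G$ preserves edges and signs, which proves (iii). By Lemma 5, any two vertices over $u\in U_i$ arise from the same $\omega$ and two values of $a_i$. They therefore have a common neighbour. Since every edge of $G$ lifts,
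$$d((u,x),(u',x'))\le3d(u,u')+2.$$
Hence $G'$ is connected, and pulling back a labelling proves (ii).

For a function $f$ on vertices of $G'$, write $\bar f(u)=\mathrm E_xf(u,x)$.

(i) Take $f,g$ of norm at most one. Put $\tilde f(\omega)=\mathrm E_af(\pi_0\omega,S(\theta_0(\omega),a))$, and define $\tilde g$ in the same way on side $1$. The bilinear form of $G'$ equals $\mathrm E_\omega\sigma(\omega)\langle\tilde f(\omega),\tilde g(\omega)\rangle$. Applying Lemma 5 on each fibre gives
$$\|\tilde f-\bar f\circ\pi_0\|\le2^{-k}\|f-\bar f\|\le2^{1-k},$$
and likewise for $g$. The functions $\tilde f,\tilde g,\bar f,\bar g$ all have norm at most one. So the form differs by at most $2^{2-k}$ from the form of $G$ evaluated at $\bar f,\bar g$.

(iv) Let $f$ be defined on both sides of $G'$, and write $\mathcal E'=\mathcal E(f)$. Take a uniform edge and resample $a_i$. This keeps the sign and the opposite endpoint, so it changes $f\circ\pi_i'$ by at most $2\mathcal E'$ in $L_2$ norm.

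The two values of $a_i$ differ with probability at least $1/2$. Given that they differ, the two $Z$-coordinates are independent and uniform, conditionally on $\pi_i\omega$, by Lemma 5. On side $i$ we thus have
$$\|f-\bar f\|^2\le\mathrm E_{u,x,x'}\|f(u,x)-f(u,x')\|^2\le8\mathcal E'^2.$$
It follows that $\mathcal E(\bar f)\le7\mathcal E'$ on $G$. Finally, $\|f\|\le\|\bar f\|+3\mathcal E'\le(7\gamma_X(G)+3)\mathcal E'$. ∎

### A.6 Proofs of Theorem 1 and Corollary 1

We first fix parameters that do not depend on $J$. Start with $\varepsilon_1=1/2$ and $P_1=n_0=1$. Given $\varepsilon_j$, $P_j$ and $n_{j-1}$, choose $n_j\ge n_{j-1}$ so that every $n>n_j$ is $j$-admissible and
$$\sum_{n>n_j}2^{2-\lfloor n^{1/4}\rfloor}\le\varepsilon_j/2. \tag{6}$$
Put $\delta_j=2^{-j}/(3P_j)$. Lemma 2, applied to $(j,\delta_j,\varepsilon_j/2)$, gives the $j$-th frame and a number $\varepsilon_{j+1}\le1/2$. Let $\mathcal T_j$ be the set of far pairs of this frame, and put $P_{j+1}=P_j|\mathcal T_j|$.

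Let $G_{J,J+1}$ consist of two vertices joined by $2^{n_{J+1}}$ edges, half of them negative. It has norm $0$ for every $X$, and systole $2$. For $j=J,\dots,1$, form the cube product of $G_{J,j+1}$ with the $j$-th frame. Its exponent is at least $n_{j+1}\ge n_j$. Apply Lemma 3 with index $j$ until the exponent is $n_j$, and call the result $G_{J,j}$. The number of these applications depends only on $j$. Set $G_J=G_{J,1}$, which has degree $2^{n_1}$.

(i) For $j\le J$, Lemma 1(i) gives the product at level $j$ a labelling with first parameter $3\delta_j$. Its distance parameter depends only on $j$. Carry it through the remaining operations using part (ii) of Lemmas 1 and 3. On $G_J$ the first parameter becomes $3\delta_jP_j=2^{-j}$, and the distance parameter $L_j$ is independent of $J$. For the finitely many $J<j$, use the constant labelling and enlarge $L_j$ to the largest diameter. Proposition 1(iii) now applies.

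(ii) This follows from part (iii) of Lemmas 1 and 3.

(iii) After complexifying if necessary, choose $j_0$ with $X\in\mathcal X_j$ for all $j\ge j_0$. Downward induction using Lemma 2, Lemma 3(i) and (6) gives $\lambda_X(G_{J,j})\le\varepsilon_j$ for $j_0\le j\le J+1$. By Proposition 1(i), $\gamma_X(G_{J,j_1})\le4$ for $j_1=\min(j_0,J+1)$. The remaining operations belong to levels below $j_0$, and their number and parameters are bounded independently of $J$. Part (iv) of Lemmas 1 and 3 therefore bounds $\gamma_X(G_J)$ uniformly. This proves Theorem 1.

For Corollary 1, let $F_J:V(\widetilde G_J)\to X$ be uniformly Lipschitz. By (2) there are vertices $p_J$ with $\|F_J(p_J)-F_J(\iota p_J)\|$ bounded, whereas $d(p_J,\iota p_J)\to\infty$. So these maps do not form a coarse embedding.

Next, compose uniformly Lipschitz maps from an expander into the graphs $\widetilde G_J$ with the covering projections and the maps $\varphi_J$. By (1) for Hilbert space, half of the vertices land in a ball of bounded radius. By (3) and the degree bound, the preimage of this ball in $\widetilde G_J$ has bounded cardinality. Hence some fibre contains a fixed proportion of the vertices. ∎

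### A.7 Proof of Theorem 2

We use Lafforgue's theorem [12]: there is a sequence of finite connected simple graphs, with degrees at most some $d_0$, that is an $X$-expander for every $X$ of nontrivial type.

*Construction.* Fix $J$ and write $B=B_J$. Applying (2) to the indicator of a component shows that $\widetilde B$ is connected. Put $R=\min_pd(p,\iota p)-1$, which tends to infinity with $J$.

Take a graph $H$ from Lafforgue's sequence, with at least $J$ vertices and large enough for the following two choices. First, add fewer than $|V(B)|$ disjoint edges between nonadjacent vertices, so that $|E(H)|=m|V(B)|$ for an integer $m$. The graph stays simple, has degrees at most $d_0+1$, and satisfies (1) with the same constants.

Second, let $W$ be the disjoint union of $m$ copies of $B$ and the graph obtained by subdividing each edge of $H$ once. By Lemma 6, match the midpoints of the edges of $H$ with the vertices of the copies of $B$ so that no cycle of length at most $3R$ uses a matching edge.

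The vertices of $\Lambda=\Lambda_J$ are the half-edges $(v,e)$ of $H$. Join the half-edges at each $v$ into a *clique*. For each copy of $B$, add a copy of $\widetilde B$, called a *block*. In it, the fibre over the vertex matched to $e$ is identified with the two half-edges of $e$. Each vertex lies in one clique and one block, so the degrees are bounded.

*Expansion.* Let $F:V(\Lambda)\to X$ and $\mathcal Q=\sum_{pq\in E(\Lambda)}\|F(p)-F(q)\|^2$. Let $F_H(v)$ be the value of $F$ at a chosen half-edge at $v$. The clique edges give
$$\sum_{(v,e)}\|F(v,e)-F_H(v)\|^2\le\mathcal Q.$$
The involutions of the blocks exchange the two halves of each edge of $H$. So (B3) and the triangle inequality give
$$\sum_{uv\in E(H)}\|F_H(u)-F_H(v)\|^2\le3(1+C_X)\mathcal Q.$$
By (1) for $H$,
$$\sum_p\|F(p)-\mathrm EF_H\|^2\le\big(2+6(d_0+1)C(1+C_X)\big)\mathcal Q.$$
Replacing $\mathrm EF_H$ by $\mathrm EF$ costs at most a factor $4$. This proves (1) for $(\Lambda_J)$. The scalar case also shows that $\Lambda$ is connected.

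*A covering with no short loops.* Call the cliques and blocks *pieces*. Form the bipartite multigraph whose nodes are the pieces and whose edges are the vertices of $\Lambda$. Let $\mathbb T$ be its universal covering tree, with deck group $\Gamma$. On the edges at each node of $\mathbb T$, place a copy of the corresponding piece. This defines a graph $\widehat\Lambda$ with vertex set $E(\mathbb T)$. The group $\Gamma$ acts freely on it, and the quotient map is a covering $\widehat\Lambda\to\Lambda$.

For distinct vertices $p,q$ of $\widehat\Lambda$, the path in $\mathbb T$ gives a chain $p=p_0,\dots,p_k=q$. Consecutive points are distinct and lie in a common piece, and these pieces alternate between cliques and blocks. If $d_i\ge1$ is the distance from $p_{i-1}$ to $p_i$ in their piece, then $d(p,q)=\sum_id_i$.

We claim that distinct vertices with the same image in $\Lambda$ are at distance greater than $R$. Suppose that $p,q$ violate this, and let $e_i$ be the edge of $H$ underlying $p_i$. Then $e_0=e_k$. Also $e_{i-1}\ne e_i$ for every $i$. For a clique step this holds because $H$ is simple, and for a block step because $d_i\le R$.

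Choose $a<a'$ with $e_a=e_{a'}$ and $a'-a$ minimal. Then $a'-a\ge2$, and $e_{a+1}$ occurs only once among $e_a,\dots,e_{a'}$. In $W$ with its matching, a clique step gives a path of length $2$ between midpoints. A block step gives a walk of length at most $d_i+2$ that uses exactly the two matching edges at its ends.

Steps $a+1,\dots,a'$ thus give a closed walk of length at most $3R$. Exactly one of steps $a+1$ and $a+2$ is a block step, so the matching edge at $e_{a+1}$ is used exactly once. That edge therefore lies on a cycle of length at most $3R$, a contradiction.

By the claim and path lifting, the covering is isometric on sets of diameter at most $R/2$.

*The Hilbert space map.* We use the usual embedding of a tree of spaces; compare [4]. On a block $P$ of $\widehat\Lambda$, let $\varphi_P$ be the projection to $B$ followed by $\varphi_J$. On a clique, let $\varphi_P=0$. Put $\psi_P(p)=(2^{-1/2}\mathbf 1_p,\varphi_P(p))$, where $\mathbf 1_p\in\ell_2(P)$. Let $\mathrm{pr}_P(p)$ be the edge at the node $P$ that is nearest to $p$ in $\mathbb T$. Fix a base point $p_*$ and define
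$$\Xi(p)=\bigoplus_P\big(\psi_P(\mathrm{pr}_Pp)-\psi_P(\mathrm{pr}_Pp_*)\big).$$
The projections of $p$ and $q$ differ only in the pieces $P_1,\dots,P_k$ of their chain. Hence
$$\|\Xi(p)-\Xi(q)\|^2=\sum_{i=1}^k\big(1+\|\varphi_{P_i}(p_{i-1})-\varphi_{P_i}(p_i)\|^2\big). \tag{7}$$
This expression is $\Gamma$-invariant. So $\Gamma$ acts by affine isometries on the closed real affine span of the image, and $\Xi$ is equivariant. After adding a summand with trivial action, we identify this span with one separable Hilbert space $\mathcal H$ for all $J$.

Let $0<d=d(p,q)\le R/2$. By (7), $\|\Xi(p)-\Xi(q)\|\le\sqrt2\,d$. If $k\ge\sqrt d$, the norm is at least $d^{1/4}$. Otherwise some $d_i$ exceeds $\sqrt d\ge1$, so step $i$ is a block step. Its length is preserved by the projection to $B$, since $2d_i\le R$. In either case,
$$\min\{d^{1/4},\rho(\sqrt d)\}\le\|\Xi(p)-\Xi(q)\|\le\sqrt2\,d. \tag{8}$$

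*The fibred embedding.* We follow the proof of [5, Theorem 2.2], using (8) only at short distances. For $x\in V(\Lambda)$, let $\mathcal H_x$ be the set of $\Gamma$-orbits $[p,\zeta]$, where $p$ lies over $x$ and $\zeta\in\mathcal H$. Put $s(x)=[p,\Xi(p)]$.

Given $r$, take $J$ so large that $R\ge4r$, and let $A$ have diameter less than $r$. Lift geodesics from one point of $A$ to obtain a lift $x\mapsto p_A(x)$. Its image has diameter less than $2r$, so the lift is isometric. Define $t_A(x)[p_A(x),\zeta]=\zeta$. Condition (a) follows from (8).

Finally, let $x,x'\in A\cap A'$, and take $g\in\Gamma$ with $p_A(x)=g\,p_{A'}(x)$. The vertices $p_A(x')$ and $g\,p_{A'}(x')$ both lie over $x'$ and are within distance $2r\le R$ of each other. They are equal by the claim. Thus $t_A(x')t_{A'}(x')^{-1}$ is the action of $g$ for every $x'\in A\cap A'$, which is condition (b). ∎
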